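# Finite-time blow-up for the fully parabolic Keller–Segel–(Navier–)Stokes system in every three-dimensional domain

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded domain with smooth boundary. We consider

$$
\begin{aligned}
n_t+u\cdot\nabla n&=\Delta n-\nabla\cdot\big(n(1+n)^{-\alpha}\nabla c\big),\\
c_t+u\cdot\nabla c&=\Delta c-c+n,\\
u_t+\lambda(u\cdot\nabla)u+\nabla P&=\Delta u+n\nabla\Phi+f,\qquad \nabla\cdot u=0,
\end{aligned}\tag{1.1}
$$

with $\partial_\nu n=\partial_\nu c=0$ and $u=0$ on $\partial\Omega$. Here $\lambda\in\{0,1\}$, $\Phi\in C^2(\overline\Omega)$, and $f\in C^1(\overline\Omega\times[0,\infty))$ is bounded. The initial velocity $u_0\in H^2\cap H^1_0$ is divergence free. The classical sensitivity is $\alpha=0$.

### Previous results

Winkler [17] proved that for $\lambda=0$ and $\alpha>1/3$ all solutions are global and bounded. His evidence that $1/3$ is critical comes from switching the fluid off and taking $\Omega$ to be a ball.

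For the fully parabolic system without fluid, finite-time blow-up is known under radial symmetry. This is due to Herrero–Velázquez [8] in the plane, Winkler [16] in higher dimensions, and Cieślak–Stinner [3] for saturated sensitivities; see [2, 14] for recent extensions. Without symmetry, Horstmann–Wang [9] found planar solutions that become unbounded in finite or infinite time.

A fluid destroys radial symmetry and the monotonicity of the free energy, and in related models it can prevent blow-up [10, 12]. Li–Zhou [13] proved blow-up with buoyancy for the *parabolic–elliptic* system on $\mathbb R^3$ with $\alpha=0$. They use an explicit self-similar solution of that simplified system.

To my knowledge, three things were unknown for the fully parabolic system in three dimensions: finite-time blow-up in a general domain, finite-time blow-up with buoyancy, and the existence of smooth positive backward self-similar solutions. We establish all three.

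### Results

For $0\le\alpha\le 1/3$ put
$$a=\frac1{1-\alpha},\qquad \kappa=\frac32-a,\qquad \varrho(x,t)=(|x|^2+|t|)^{1/2}.$$

**Theorem 1.** *There is $\alpha_*<1/3$ such that the following holds for every $\alpha\in[0,1/5)\cup(\alpha_*,1/3)$.*

**(a)** *The system*
$$N_t=\Delta N-\nabla\cdot(N^{1-\alpha}\nabla V),\qquad V_t=\Delta V+N\tag{1.2}$$
*has a smooth self-similar solution on $\mathbb R^3\times(-\infty,0)$ with*
$$N\asymp\varrho^{-2a},\qquad|\nabla V|\lesssim\varrho^{1-2a}.\tag{1.3}$$
*For $\alpha<1/5$ it has infinitely many.*

**(b)** *Fix any $\Omega,\lambda,\Phi,f,u_0$ as above, any $x_0\in\Omega$ and any $M>0$. For every sufficiently small $T>0$ there are positive $n_0,c_0\in C^\infty(\overline\Omega)$ with $\int_\Omega n_0=M$ such that the classical solution of (1.1) exists on $[0,T)$ and satisfies, for some $\delta>0$,*
$$|n(x,t)-N(x-x_0,t-T)|\lesssim\big(|x-x_0|^2+T-t\big)^{-a+\delta/2}.$$
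*In particular $\|n(t)\|_\infty\asymp(T-t)^{-a}$ as $t\uparrow T$, and $x_0$ is the only blow-up point.*

Combining this with [17] answers the question of that paper with the fluid switched on.

**Corollary.** *Let $\lambda=0$. For each fixed $\Omega,\Phi,f,u_0$, the supremum of the exponents $\alpha$ for which (1.1) has a solution blowing up in finite time is $1/3$.*

For a prescribed flow, a different argument covers all $0<\alpha<1/3$ and gives open sets of data. Define $G\ge0$ by $G''(n)=(1+n)^\alpha/n$ and $G(1)=G'(1)=0$, and set
$$\mathcal F(n,c)=\int_\Omega\Big(G(n)-nc+\tfrac12|\nabla c|^2+\tfrac12c^2\Big).$$

**Theorem 2.** *Let $0<\alpha<1/3$ and $L>0$. Let $u\in C^1(\overline\Omega\times[0,1])$ be divergence free and tangent to $\partial\Omega$. There is $\Lambda$ such that the solution of the first two equations of (1.1) blows up before time $1$ whenever the positive data $(n_0,c_0)\in C^0(\overline\Omega)\times W^{1,\infty}(\Omega)$ satisfy $\int(n_0+c_0)\le L$ and $\mathcal F(n_0,c_0)<-\Lambda$.*

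Such data exist for every mass (§6). Thus, without fluid, finite-time blow-up occurs in every domain, for every mass and every $\alpha\in[0,1/3)$.

**What is not proved.** With buoyancy, the range $1/5\le\alpha\le\alpha_*$ remains open, and $\alpha_*$ is not explicit. Only a profile is missing there, since §5 applies to all $\alpha<1/3$. The endpoint $\alpha=1/3$ is not treated.

**Methods.** In §3 we match solutions near a singular steady state, following the scheme of [4, 15]; see also [1, 7]. Our ODE has order four, and we prove the required transversality by complex analysis. In §4 we use a Laplace transform and complete monotonicity at $\alpha=1/3$, followed by degree theory. In §5 we combine the observation of [13] that the fluid is subcritical with inner–outer gluing as in [5]. In §6 we follow the energy–dissipation strategy of [16], replacing symmetry by a Pohozaev field adapted to the solution. Auxiliary notation is local to each section.

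## 2. The profile equations

A *profile* is a solution on $0<s<\infty$ of

$$
\begin{aligned}
U'&=U-2\kappa m-2U^{1-\alpha}\omega,&\qquad 3m+2sm'&=U,\\
\gamma'&=\gamma-U+2\kappa\omega,&3\omega+2s\omega'&=U-\gamma,
\end{aligned}\tag{2.1}
$$

with $U\asymp(1+s)^{-a}$ and $|m|+|\omega|+|\gamma|\lesssim(1+s)^{-a}$. On bounded functions, the inverses of $3+2s\partial_s$ and $1-\partial_s$ are
$$\mathcal Ag(s)=\int_0^1g(sr^2)r^2\,dr,\qquad \mathcal Rg(s)=\int_0^\infty e^{-r}g(s+r)\,dr.$$
Thus $m=\mathcal AU$ and $\omega=\mathcal A(U-\gamma)$, and bootstrapping shows that a profile is smooth on $[0,\infty)$.

Given a profile, put $s=|x|^2/(4|t|)$ for $t<0$ and define
$$N=|t|^{-a}U(s),\qquad\nabla V=-|t|^{-a}\omega(s)\,x,\qquad V_t=|t|^{-a}\gamma(s).$$
The last two prescriptions are compatible because (2.1) gives
$$\gamma'=-2(a\omega+s\omega').\tag{2.2}$$
The equation for $\omega$ says that $V_t=\Delta V+N$. Moreover,
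$$\nabla N-N^{1-\alpha}\nabla V=|t|^{-a-1}(U/2-\kappa m)\,x,$$
and this field has divergence $|t|^{-a-1}(aU+sU')=N_t$. So (1.2) and (1.3) hold. Integrating radially from the unit sphere also gives $|V|\lesssim\varrho^{1-2a}$ on bounded sets.

To prove Theorem 1(a), it therefore suffices to construct profiles.

## 3. Profiles for $0\le\alpha<1/5$

Here $1\le a<5/4$. Put $D=s\partial_s$ and
$$(X,Y,Z,\Theta)=s^a(U,\omega,m,\gamma),\qquad p=X-2\kappa Z,\qquad q=X-2\kappa Y-\Theta.$$
Then (2.1) becomes
$$DX=aX-2X^{1-\alpha}Y+sp,\quad DY=\frac q2,\quad DZ=\frac p2,\quad D\Theta=a\Theta-sq.\tag{3.1}$$
It has the constant solution $W_*=(2\kappa Z_*,Z_*,Z_*,0)$, where $(2\kappa Z_*)^{1-\alpha}=a\kappa$.

With $d=a-1-\kappa$, the linearization at $W_*$ is
$$
\begin{aligned}
DY&=q/2,&Dp&=(s+d)p+2\kappa(a-1)Z-2a\kappa Y,\\
DZ&=p/2,&Dq&=(s-1)p+(s+d+1)q-2\kappa Z.
\end{aligned}\tag{3.2}
$$
Its exponents at $s=0$ are $a,-\kappa,\mu,\bar\mu$, where
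$$\mu=-\sigma+i\nu,\qquad\sigma=\tfrac54-a\in(0,\tfrac14],\qquad\nu=\sqrt{\kappa-\sigma^2}>0.$$
No two exponents differ by an integer. Hence (3.2) has a basis $W_a,W_{-\kappa},W_\mu,W_{\bar\mu}$ in which each $s^{-\ell}W_\ell$ is entire and nonzero at $0$. We take the first two real and the last two conjugate. The leading coefficient of $W_a$ has a nonzero $\Theta$-component.

### 3.1. Exterior solutions and transversality

In the coordinates $(Y,Z,p,q)$, system (3.1) gives
$$\binom pq'=J\binom pq+\frac Fs,\qquad J=\begin{pmatrix}1&0\\1&1\end{pmatrix},$$
where $F=F(Y,Z,p,q)$ is smooth near $W_*$ and vanishes there. For small $h\in\mathbb R^2$ consider
$$\binom pq(s)=-\int_s^\infty e^{(s-r)J}F\,\frac{dr}r,\qquad\binom YZ(s)=\binom{Z_*}{Z_*}+h-\frac12\int_s^\infty\binom qp\frac{dr}r.\tag{3.3}$$
For large $s_1$ this is a contraction near $W_*$ in the norm
$$\sup_{s\ge s_1}\big(|Y-Z_*|+|Z-Z_*|+s^{1/2}(|p|+|q|)\big).$$
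We obtain solutions $W^{\rm ext}_h$ depending smoothly on $h$. Given $s_0>0$, for small $h$ they extend to $[s_0,\infty)$ and stay close to $W_*$. Their derivatives $E_1,E_2$ with respect to $h$ at $0$ solve (3.2).

**Lemma 3.1.** *The solutions $W_a,E_1,E_2$ are linearly independent, and their complex span does not contain $W_\mu$.*

*Proof.* If $\operatorname{Im}s\ge0$, then $|s+re^{i\pi/4}|\gtrsim|s|+r$ for $r\ge0$. So the linearized version of (3.3) can also be solved by integrating along these rays, on the union of the rays starting at $\operatorname{Im}s\ge0$, $|s|\ge s_1$. The resulting holomorphic solutions agree with $E_1,E_2$ on the positive axis, by uniqueness in (3.3). Consequently, as $|s|\to\infty$ in the closed upper half-plane:

- the $(Y,Z)$-components of $E_1,E_2$ tend to $(1,0),(0,1)$;
- their $(p,q)$-components are $O(1/|s|)$;
- the $p$-component of $E_1$ is $(2a\kappa+o(1))/s$.

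If $W_a$ were a combination of $E_1,E_2$, the real entire function $s^{-a}W_a$ would tend to zero at infinity in both half-planes. This contradicts Liouville's theorem and proves independence.

Suppose the span contains $W_\mu$. Then it equals $\operatorname{span}(W_a,W_\mu,W_{\bar\mu})$. Let $\eta=(\eta_Y,\eta_Z,\eta_p,\eta_q)$ be the row of the inverse fundamental matrix corresponding to $W_{-\kappa}$. It annihilates $E_1,E_2$, and $s^{-\kappa}\eta$ is a real entire function. The asymptotics above give
$$\eta_Z=O\Big(\frac{|\eta_p|+|\eta_q|}{|s|}\Big),\qquad s\eta_Y=-(2a\kappa+o(1))\eta_p+O(|\eta_q|).$$
The adjoint equations include
$$D\eta_p=-\tfrac12\eta_Z-(s+d)\eta_p-(s-1)\eta_q,\qquad D\eta_q=-\tfrac12\eta_Y-(s+d+1)\eta_q.$$
Therefore $\zeta=e^s(\eta_p,s\eta_q)^T$ is not identically zero, and
$$D\zeta=\left[\begin{pmatrix}-d&-1\\a\kappa&-d\end{pmatrix}+o(1)\right]\zeta.$$
By Gronwall's inequality along rays from the origin, and by reflection, the entire function $s^{-\kappa}\zeta$ grows at most polynomially. So it is a polynomial, of degree $k$ say. Comparing leading coefficients shows that the real number $k+\kappa$ is an eigenvalue of the displayed matrix. But its eigenvalues are $-d\pm i\sqrt{a\kappa}$. ∎

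### 3.2. Interior solutions

Let $(X_0,Y_0)$ solve
$$DX=aX-2X^{1-\alpha}Y,\qquad DY=X/2-\kappa Y,$$
with $X_0\sim s^a$ and $Y_0\sim s^a/3$ at $0$. This is the regular radial solution in $\mathbb R^3$ of $-\Delta v=(\alpha v)^{1/\alpha}$, where $1/\alpha>5$, or of $-\Delta v=e^v$ if $\alpha=0$. It is classical [11] that this solution is global, with $X_0>0$, and asymptotic to the singular solution. That is, $(X_0,Y_0)\to(2\kappa Z_*,Z_*)$.

The limit is a focus with eigenvalues $\mu,\bar\mu$. Hence $X_0\asymp Y_0\asymp\min(s^a,1)$, and we can normalize $W_\mu=s^\mu(\mathbf v+O(s))$ so that
$$(X_0,Y_0,Y_0,0)=W_*+\operatorname{Re}(s^\mu\mathbf v)+o(s^{-\sigma})\qquad(s\to\infty).\tag{3.4}$$
Put $(X_\varepsilon,Y_\varepsilon)(s)=(X_0,Y_0)(s/\varepsilon)$ and $w(s)=\min\{(s/\varepsilon)^a,(s/\varepsilon)^{-\sigma}\}$.

**Lemma 3.2.** *Fix a sufficiently small $s_0>0$. For $b$ in any bounded interval and all small $\varepsilon$, system (3.1) has a solution on $(0,s_0]$, continuous in $(\varepsilon,b)$, with $\Theta(s_0)=b\varepsilon^\sigma$ and*
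$$W^{\rm int}_{\varepsilon,b}=(X_\varepsilon,Y_\varepsilon,Y_\varepsilon,0)+O\big((s+\varepsilon)w\big).$$

*Proof.* Write $(X,Y,Z)=(X_\varepsilon,Y_\varepsilon,Y_\varepsilon)+\xi$. We must solve
$$\Theta(s)=b\varepsilon^\sigma(s/s_0)^a+\int_s^{s_0}(s/r)^aq(r)\,dr,\tag{3.5}$$
$$D\xi=\mathsf M(s/\varepsilon)\xi+\big(sp+Q(\xi),\,-\Theta/2,\,0\big).\tag{3.6}$$
Here $Q(\xi)=O(X_\varepsilon^{-\alpha}|\xi|^2)$ is a Taylor remainder, and
$$\mathsf M=\begin{pmatrix}a-2(1-\alpha)X_0^{-\alpha}Y_0&-2X_0^{1-\alpha}&0\\ 1/2&-\kappa&0\\ 1/2&0&-\kappa\end{pmatrix}.$$
Use the norm $\|g\|=\sup|g|/((s+\varepsilon)w)$.

We claim that $D\xi=\mathsf M(s/\varepsilon)\xi+(g_1,g_2,0)$ has a solution, linear in $g$, with
$$\|\xi\|\lesssim\sup\frac{|g_1|}{sw}+\|g_2\|.\tag{3.7}$$
On $(0,\varepsilon]$ we have $\mathsf M(s/\varepsilon)=\mathsf M(0)+O(s/\varepsilon)$. Use Duhamel's formula from $s=0$ with propagator $(s/r)^{\mathsf M(0)}$. This propagator is $O((s/r)^a)$ and acts as $(s/r)^{-\kappa}$ on the second basis vector. Gronwall's inequality for $|\xi|/w$ gives (3.7) on this interval.

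On $[\varepsilon,s_0]$ we have $\mathsf M(s/\varepsilon)=\mathsf M(\infty)+O((s/\varepsilon)^{-\sigma})$. The eigenvalues of $\mathsf M(\infty)$ are $\mu,\bar\mu,-\kappa$, and $\kappa>\sigma$. So the full propagator is $O((s/r)^{-\sigma})$, which completes the proof of (3.7).

Since $X_\varepsilon-2\kappa Y_\varepsilon=O(w)$, we have $|p|+|q|\lesssim(1+s_0\|(\xi,\Theta)\|)w$. Since $a+\sigma=5/4>1$, the right side of (3.5) has norm at most
$$C\big(|b|s_0^{\sigma-1}+1+s_0\|(\xi,\Theta)\|\big).$$
Finally, $(s+\varepsilon)w\lesssim\varepsilon^\sigma X_\varepsilon$ and $|Q(\xi)|\lesssim\varepsilon^\sigma\|\xi\|^2sw$.

Update $\Theta$ by (3.5), and then update $\xi$ by (3.6), using the new $\Theta$. These estimates and their versions for differences give a contraction on a large ball, if first $s_0$ and then $\varepsilon$ is small. The fixed point depends continuously on the parameters. ∎

### 3.3. Matching

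Take $s_0$ so small that the $\Theta$-component of $W_a(s_0)$ is nonzero. Put $\varepsilon=\exp(-(\vartheta+2\pi k)/\nu)$, so that $(s/\varepsilon)^\mu=\varepsilon^\sigma e^{i\vartheta}s^\mu$, and let $k\to\infty$.

By (3.4) and Lemma 3.2, $\varepsilon^{-\sigma}(W^{\rm int}_{\varepsilon,b}-W_*)$ is locally bounded on $(0,s_0]$. Every limit solves (3.2) and equals $\operatorname{Re}(e^{i\vartheta}W_\mu)+O(s^{1-\sigma})$. So the limit is $\operatorname{Re}(e^{i\vartheta}W_\mu)+b'W_a$, where $b'$ is determined by $\Theta(s_0)=b$. Therefore
$$\varepsilon^{-\sigma}\big(W^{\rm int}_{\varepsilon,b}-W^{\rm ext}_{\varepsilon^\sigma h}\big)(s_0)\longrightarrow\big(\operatorname{Re}(e^{i\vartheta}W_\mu)+b'W_a-h_1E_1-h_2E_2\big)(s_0),$$
locally uniformly in the coordinates $(\vartheta,b',h)\in\mathbb R^4$.

By Lemma 3.1, a nonzero functional annihilating $W_a,E_1,E_2$ sends the limit to $A\cos(\vartheta-\vartheta_0)$ with $A\ne0$. So the limit map has a nondegenerate zero. By Brouwer degree, the interior and exterior solutions match for every large $k$.

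The matched solution has $X\asymp\min((s/\varepsilon)^a,1)$, and its other components are $O(X)$. It is therefore a profile, with $U(0)\sim\varepsilon^{-a}$. This gives infinitely many profiles.

## 4. Profiles for $\alpha$ close to $1/3$

### 4.1. A compact fixed point problem

Let $\mathcal Z=C([0,\infty])$ and $\alpha\in[1/4,1/3]$. For strictly positive $w\in\mathcal Z$ put $g=(1+s)^{-a}$ and $\omega=gw$. We define $\mathcal T_\alpha w$ in two steps.

**From $\omega$ to $U$.** We solve
$$(1-\partial_s-2\kappa\mathcal A)U=2\omega U^{1-\alpha}.\tag{4.1}$$
If $\alpha=1/3$, then $\kappa=0$, and the unique bounded positive solution is
$$U=h^3,\qquad h=2(1-3\partial_s)^{-1}\omega=\frac23\int_0^\infty e^{-r/3}\omega(s+r)\,dr.$$

Let $\alpha<1/3$. The operator on the left of (4.1) has the positive inverse $\mathcal S=(I-2\kappa\mathcal{RA})^{-1}\mathcal R$ on bounded functions. Put
$$g_1=(3+2s\partial_s)g=2\kappa g+2a(1+s)^{-a-1}.$$
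Since $\mathcal Ag_1=g$, that operator sends $g$ to a function at least $a(1+s)^{-a-1}$, and sends $g_1$ to $O((1+s)^{-a-1})$. Hence
$$\kappa g\lesssim\mathcal S(1+s)^{-a-1}\le g/a.$$
So $U\mapsto\mathcal S(2\omega U^{1-\alpha})$ preserves the class $U\asymp g$. It contracts the metric $\|\log(U_1/U_2)\|_\infty$ by the factor $1-\alpha$. Let $U$ be its fixed point.

In both cases, uniformly in $\alpha$,
$$\kappa\min w\lesssim(U/g)^\alpha\lesssim\max w,\qquad U^\alpha\ge2\alpha\int_0^\infty e^{-\alpha r}\omega(s+r)\,dr.\tag{4.2}$$
The last inequality follows from $(1-\alpha^{-1}\partial_s)U^\alpha\ge2\omega$.

By (4.1), $U'$ is also bounded. These bounds, Arzelà–Ascoli and uniqueness show that $U$ depends continuously on $(\alpha,w)$ in the norm $\|U\|_E=\sup(1+s)|U|$. This includes $\alpha=1/3$.

**From $U$ to $\mathcal T_\alpha w$.** The operators $\mathcal A,\mathcal R$ have norm at most one for $\|\cdot\|_E$, and $2\kappa<1$. So the linear system
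$$\tilde\omega=\mathcal A(U-\gamma),\qquad\gamma=\mathcal R(U-2\kappa\tilde\omega)$$
is uniquely solvable in this norm. Put $\mathcal T_\alpha w=\tilde\omega/g$. By (2.2),
$$\big(s^a\tilde\omega+\tfrac12s^{a-1}\gamma\big)'=\tfrac{a-1}2s^{a-2}\gamma=O(s^{-3/2})\qquad(s\ge1).$$
Thus $\mathcal T_\alpha w$ converges at infinity at the uniform rate $O(s^{-1/2})$. It is also locally Lipschitz, uniformly for bounded $w$.

Consequently $(\alpha,w)\mapsto\mathcal T_\alpha w\in\mathcal Z$ is continuous and compact. For $\alpha<1/3$, every positive fixed point gives a profile. The map $\mathcal T=\mathcal T_{1/3}$ is a compact cubic map on all of $\mathcal Z$, given by $\tilde\omega=\mathcal A(I-\mathcal R)h^3$.

By stability of the Leray–Schauder degree, the next proposition completes the proof of Theorem 1(a).

**Proposition 4.1.** *The map $\mathcal T$ has an isolated, strictly positive fixed point of index $\pm1$.*

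### 4.2. Proof of Proposition 4.1

Write $\mathcal Lv(s)=\int_0^\infty e^{-Bs}v(B)\,dB$, and set
$$k(B)=\frac{2B^{1/2}}{1+3B},\qquad j(B)=\frac1{2B^{1/2}(1+B)},\qquad\mathcal N\psi=j\cdot(k\psi)^{*3},$$
where $*$ is convolution on the half-line. If $\omega=\mathcal L[B^{1/2}\psi]$, then $h=\mathcal L[k\psi]$ and
$$(3+2s\partial_s)\omega=\mathcal L[-2B^{3/2}\psi'],\qquad(I-\mathcal R)h^3=\mathcal L[2B^{3/2}\mathcal N\psi].\tag{4.3}$$
This leads to the Volterra problem
$$\psi_\tau'=-\mathcal N\psi_\tau,\qquad\psi_\tau(0)=\tau>0.$$
Its solution is analytic in $\tau$ on compact intervals of existence. It decreases until its first zero $B_\tau\in(0,\infty]$. A finite first zero is transversal, so $\mathcal O=\{\tau:B_\tau<\infty\}$ is open. For $\tau\in\mathcal O$ we set $\psi_\tau=0$ beyond $B_\tau$.

**Step 1: $\mathcal O$ is nonempty.** Otherwise, along a sequence $\tau\to\infty$, the functions $\tau^{-1}\psi_\tau(\tau^{-1/2}B)$ converge locally uniformly to a solution of
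$$\Psi'=-4B^{-1/2}(B^{1/2}\Psi)^{*3},\qquad\Psi(0)=1,\qquad0\le\Psi\le1.$$
Then $H=\mathcal L[2B^{1/2}\Psi]$ is positive, decreasing and log-convex. It solves $3H+2sH'=-2(H^3)'$, that is,
$$-\frac{H'}H=\frac3{2(s+3H^2)}.$$
Log-convexity forces
$$0\le(s+3H^2)'=1-\frac{9H^2}{s+3H^2}.$$
Hence $6H(s)^2\le s$ for all $s>0$, which is impossible as $s\downarrow0$.

**Step 2: bounds at the threshold.** In a triple convolution, one variable is at least $B/3$. So for nonnegative nonincreasing $\psi$,
$$\mathcal N\psi(B)\le C_0\,\eta_\psi(B)\frac{\psi(B/3)}B,\qquad\eta_\psi(B)=\frac1B\Big(\int_0^Bb^{-1/2}\psi(b)\,db\Big)^2.$$
Suppose that $\tau\in\mathcal O$ and $\eta_{\psi_\tau}\le1/(9C_0)$ for $B>B_*$. Let $S=\sup B^2\psi_\tau<\infty$. Since $\psi_\tau(B)\le\int_B^\infty\mathcal N\psi_\tau$, we get $B^2\psi_\tau(B)\le S/2$ for $B>B_*$. Therefore
$$S\le\tau B_*^2.\tag{4.4}$$
For small $\tau$ we could take $B_*=0$, because $\eta_{\psi_\tau}\le4\tau^2$. Thus $\tau_*=\inf\mathcal O>0$, and $\tau_*\notin\mathcal O$.

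The positive function $\psi_*=\psi_{\tau_*}$ tends to zero, since otherwise $\mathcal N\psi_*\gtrsim1/B$ at infinity. Take $\tau_i\in\mathcal O$ with $\tau_i\downarrow\tau_*$. By monotonicity in $B$ and local convergence to $\psi_*$, one value of $B_*$ works for all large $i$. By (4.4), these $\psi_{\tau_i}$ and $\psi_*$ are bounded in the norm
$$\|\psi\|=\sup(1+B)^2|\psi|.$$
Let $K-1$ be a bound.

**Step 3: a scalar defect that changes sign.** Fix a large $B_1$. For $\tau$ near $\tau_*$ and $\varphi$ supported in $[B_1,\infty)$, define
$$\mathcal J_\tau\varphi(B)=\int_B^\infty\mathcal N\big(\psi_\tau\mathbf 1_{[0,B_1)}+\varphi\big),\qquad B\ge B_1.$$
Convolution preserves the bound $O((1+B)^{-5/2})$. So on the ball $\|\varphi\|\le K$, the map $\mathcal J_\tau$ has size $O(K^3/B_1)$ and Lipschitz constant $O(K^2/B_1)$. It has a fixed point $\varphi_\tau$, analytic in $\tau$. Put
$$d(\tau)=\psi_\tau(B_1)-\varphi_\tau(B_1).$$

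The map $\mathcal J_\tau$ preserves order on nonnegative functions. For $\tau\le\tau_*$, the tail of $\psi_\tau$ is a positive supersolution. Iterating from zero gives $d(\tau)\ge0$. For large $i$, the tail of $\psi_{\tau_i}$ is a subsolution in the ball, strict at $B_1$. Iterating from it gives $d(\tau_i)<0$. By analyticity, $\tau_*$ is an isolated zero at which $d$ changes sign.

Define elements of $\mathcal Z$ by
$$w_\tau=(1+s)^{3/2}\mathcal L\big[B^{1/2}(\psi_\tau\mathbf 1_{[0,B_1)}+\varphi_\tau)\big],\qquad z=(1+s)^{3/2}\mathcal L\big[B^{1/2}\mathbf 1_{[0,B_1)}\big].$$
By (4.3),
$$w_\tau-\mathcal Tw_\tau=d(\tau)z,\qquad w_\tau(\infty)=\Gamma(3/2)\tau.\tag{4.5}$$
In particular, $w_*=w_{\tau_*}$ is a strictly positive fixed point.

**Step 4: the index.** Consider the compact perturbation of the identity on $\mathcal Z\times\mathbb R$ given by
$$\mathcal H(w,d)=\big(w-\mathcal Tw-dz,\;w(\infty)/\Gamma(3/2)\big).$$
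We claim that $\mathcal H'(w_*,0)$ is injective. An element of its kernel gives a bounded function $\dot\omega$, which is $o(s^{-3/2})$ at infinity, and a number $\dot d$ with
$$(3+2s\partial_s)\dot\omega=3(I-\mathcal R)(h_*^2\dot h)+2\dot d\,B_1^{3/2}e^{-B_1s},\qquad\dot h=2(1-3\partial_s)^{-1}\dot\omega.\tag{4.6}$$
This equation has at most one solution on $(0,\infty)$ that is $o(s^{-3/2})$ at infinity. Indeed, for the difference $v$ of two solutions, $\theta(s)=\sup_{r\ge s}r^{3/2}|v(r)|$ satisfies $\theta(s)\lesssim\int_s^\infty r^{-4}\theta(r)\,dr$, so $\theta=0$.

Let $\chi=0$ on $[0,B_1)$, and for $B\ge B_1$ solve
$$\chi(B)=-\dot d-3\int_{B_1}^Bj\cdot\big((k\psi_*)^{*2}*(k\chi)\big).$$
The integral operator has norm $O(1/B_1)$ on $L^\infty$, so $|\chi+\dot d|\le|\dot d|/2$ on $[B_1,\infty)$. By (4.3), $\mathcal L[B^{1/2}\chi]$ solves (4.6). It decays exponentially and hence equals $\dot\omega$. But it is unbounded as $s\downarrow0$ unless $\dot d=0$. This proves the claim.

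By the Fredholm alternative, $\mathcal H$ is a local diffeomorphism. Write $\hat d(v,\tau)$ for the second component of its inverse. By (4.5), $\hat d(0,\tau)=d(\tau)$, so $w_*$ is an isolated fixed point.

Its index equals the index of $(w,d)\mapsto(w-\mathcal Tw-dz,d)$. That map is $\mathcal H$ followed by $(v,\tau)\mapsto(v,\hat d(v,\tau))$. The product formula and the sign change of $d$ give index $\pm1$. ∎

## 5. From a profile to blow-up: proof of Theorem 1(b)

Let $\alpha\in[0,1/3)$, and let $(N,V)$ come from any profile. Translate so that $x_0=0$ and the time interval is $[-T,0)$, with $T\le1$. All constants below are independent of $T$.

Since $2a<3$, we can fix exponents
$$1<k<\frac3{2a},\qquad\ell>3,\qquad\frac1k-\frac1\ell<\frac23.$$

Let $\mathsf d$ be the parabolic distance. Suppose a measure $\mathfrak m$ gives mass at most $r^\theta$ to each parabolic ball of radius $r$. If $0<e,b<\theta<e+b$, then
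$$\int\mathsf d(z,z')^{-e}\varrho(z')^{-b}\,d\mathfrak m(z')\lesssim\varrho(z)^{\theta-e-b}.\tag{5.1}$$
To see this, sum over dyadic shells in the balls of radius $\varrho(z)/2$ about $z$ and $0$, and in their complement.

### 5.1. The linearized problem

Put $A=(1-\alpha)N^{-\alpha}\nabla V$ and $B=N^{1-\alpha}$. Then $|A|\lesssim\varrho^{-1}$ and $B\lesssim\varrho^{-2}$. On $\mathbb R^3\times(-\infty,0)$ use the norms
$$\|g\|_{X_b}=\sup\varrho^b|g|,\qquad\|g\|_{Y_b}=\sup|t|^{b/2}|g|.$$

**Lemma 5.1.** *There is $\delta\in(0,1-3/\ell)$ such that, with $\beta=2a-\delta$, the system*
$$\varphi_t=\Delta\varphi-\nabla\cdot(A\varphi+B\nabla\psi+F),\qquad\psi_t=\Delta\psi+\varphi\tag{5.2}$$
*has a solution depending linearly on $F\in X_{\beta+1}$, with*
$$\|\varphi\|_{X_\beta}+\|\nabla\psi\|_{X_{\beta-1}}+\sup_{\Omega\times[-1,0)}\varrho^{\beta-1}|\psi|\lesssim\|F\|_{X_{\beta+1}}.$$

*Proof.* Replace $\nabla\psi$ by a vector field $v$ solving $v_t=\Delta v+\nabla\varphi$. On $L^\infty\times L^\infty$, let $\Pi$ be the homogeneous evolution from $t=-1$ to $t=-1/4$, followed by the rescaling
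$$(\varphi,v)\mapsto\big(2^{-2a}\varphi(\cdot/2),\,2^{1-2a}v(\cdot/2)\big).$$
Define $\Pi_0$ in the same way with $A=B=0$. The free evolution is bounded on $[-1,0]$, so $\|\Pi_0^i\|\lesssim2^{(1-2a)i}\le2^{-i}$.

By Duhamel's formula and the decay of $A$ and $B$, the operator $\Pi-\Pi_0$ maps bounded sets to uniformly Hölder families that vanish uniformly at infinity. It is therefore compact. Hence the spectrum of $\Pi$ in $|z|>1/2$ is discrete, and we can choose $\delta$ so that it misses the circle $|z|=2^{-\delta}$.

Normalize $\|F\|_{X_{\beta+1}}=1$. By self-similarity, the rescaled states at times $-4^{-i}$, $i\in\mathbb Z$, must satisfy
$$\mathbf w_{i+1}=\Pi\mathbf w_i+\mathbf f_i,\qquad\|\mathbf f_i\|\lesssim2^{-\delta i}.$$
Sum forward on the spectral subspace inside the circle and backward on the one outside. This gives a solution with $\|\mathbf w_i\|\lesssim2^{-\delta i}$, that is, with $\varphi\in Y_\beta$ and $v\in Y_{\beta-1}$.

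Let $\mathcal Gg(t)=\int_{-\infty}^t\nabla e^{(t-t')\Delta}g(t')\,dt'$. Letting the initial time tend to $-\infty$ gives
$$v=\mathcal G\varphi,\qquad\varphi=\mathcal K\varphi-\mathcal G\cdot F,\qquad\mathcal K\varphi=-\mathcal G\cdot(A\varphi+B\,\mathcal G\varphi).$$
For $1<b<5$, the operator $\mathcal G$ maps $Y_b$ to $Y_{b-1}$. Its kernel is $O(\mathsf d^{-4})$, so by (5.1) it also maps $X_b$ to $X_{b-1}$. Note that $1<\beta<3$.

Split $\mathcal K=\mathcal K_{\rm in}+\mathcal K_{\rm out}$ by restricting $A,B$ to $|x|\le R|t|^{1/2}$ and to its complement. Then:

- $\mathcal K_{\rm in}$ maps $Y_\beta$ to $X_\beta$, since $\varrho\asymp|t|^{1/2}$ in the inner region;
- $\mathcal K_{\rm out}$ has norm $O(R^{-1})$ on $Y_\beta$;
- $\mathcal K_{\rm out}$ has norm $O(R^{-1/2})$ on $X_\beta$.

For the last statement, bound the outer indicator by $R^{-1/2}\varrho^{1/2}|t|^{-1/4}$, and apply (5.1) to $|t|^{-1/4}dx\,dt$ with $\theta=9/2$.

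For large $R$ we conclude that $\varphi=(I-\mathcal K_{\rm out})^{-1}(\mathcal K_{\rm in}\varphi-\mathcal G\cdot F)\in X_\beta$, and so $v\in X_{\beta-1}$.

Finally, $v$ is curl free and $v_t=\nabla(\nabla\cdot v+\varphi)$. This defines $\psi$ up to a constant. Fix a bump function $\zeta$ of integral one supported away from $0$, and require $\int\zeta\psi(\cdot,-1)=0$. The equation bounds $\int\zeta\psi$ on $[-1,0)$. Integrating $v$ along rays then gives the bound for $\psi$. ∎

### 5.2. The nonlinear problem

Choose $r>0$ and a cutoff $\chi\in C_c^\infty(\Omega;[0,1])$, equal to one on $\{|x|\le r\}$, with $\sup_t\int\chi N<M/2$. This is possible because $N\lesssim|x|^{-2a}$. Let $\bar n\in[0,M/|\Omega|]$ be a constant. Extend $\Psi(n)=n(1+n)^{-\alpha}$ smoothly from $[0,\infty)$ to $\mathbb R$.

The unknown is a pair $(p,q)$ on $\Omega\times[-T,0)$ in the ball
$$\|(p,q)\|:=\sup\big(\varrho^\beta|p|+\varrho^{\beta-1}(|q|+|\nabla q|)\big)\le\eta.$$
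Let $(\varphi,\psi)$ be given by Lemma 5.1 with
$$F=\mathbf 1_{\{|x|<r,\ t>-T\}}(Ap+B\nabla q).$$
Put $W=N+\varphi$, $Z=V+\psi$, and
$$n=\bar n+\chi W+p,\qquad c=\chi Z+q.$$
For small $\eta$ we have $|\varphi|+|p|\le N/2$ on $\Omega\times[-T,0)$.

**The fluid.** Since $|n|\lesssim|x|^{-2a}$, the density is bounded in $L^\infty_tL^k_x$, and it is Lipschitz in $(p,q)$ in this norm. Let $\mathsf S(t)$ be the Stokes semigroup composed with the Helmholtz projection. The standard estimates (see [6]) are
$$\|\mathsf S(t)g\|_\ell\lesssim t^{-\frac32(\frac1k-\frac1\ell)}\|g\|_k,\qquad\|\mathsf S(t)\nabla\cdot g\|_\ell\lesssim t^{-\frac12-\frac3{2\ell}}\|g\|_{\ell/2}.$$
Both singularities are integrable. For small $T$, a contraction argument therefore gives a mild solution $u$ of the fluid equation with $u(-T)=u_0$. It is bounded in $L^\infty_tL^\ell_x$, and Lipschitz in $(p,q)$ in this norm.

**The remaining equations.** Put $J=N^{1-\alpha}\nabla V+A\varphi+B\nabla\psi+F$, so that $W_t-\Delta W=-\nabla\cdot J$. The first two equations of (1.1) become
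$$p_t-\Delta p=-\nabla\cdot E_1+E_2,\qquad q_t-\Delta q=p+E_3,$$
where
$$
\begin{aligned}
E_1&=\Psi(n)\nabla c-\chi J-2W\nabla\chi+nu,\\
E_2&=-\nabla\chi\cdot J-W\Delta\chi,\\
E_3&=\bar n-c-u\cdot\nabla c+2\nabla\chi\cdot\nabla Z+Z\Delta\chi.
\end{aligned}
$$
Let $\mathsf G$ be the Neumann heat kernel of $\Omega$. We seek a fixed point of $(p,q)\mapsto(\hat p,\hat q)$, where
$$\hat p=\int_{-T}^t\!\int_\Omega(\nabla_y\mathsf G\cdot E_1+\mathsf GE_2),\qquad\hat q=\int_{-T}^t\!\int_\Omega\mathsf G\,(\hat p+E_3).$$

Write $\tilde n=\varphi+p$ and $\tilde c=\psi+q$. By the choice of $F$, the principal part of $E_1$ is the quadratic remainder
$$Q=\mathbf 1_{\{|x|<r\}}\Big[(N+\tilde n)^{1-\alpha}\nabla(V+\tilde c)-N^{1-\alpha}\nabla V-A\tilde n-B\nabla\tilde c\Big].$$
It satisfies $|Q|\lesssim\eta^2\varrho^{-\beta-1}$, with Lipschitz constant $O(\eta)$ for the same weight.

For $\xi$ bounded away from zero, $\Psi(\bar n+\xi)-\xi^{1-\alpha}$ is $O(\xi^{-\alpha})$, with derivative $O(\xi^{-1-\alpha})$. On $|x|\ge r$, all factors other than $u$ are bounded. Hence
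$$|E_1-Q|+|E_2|\le g\varrho^{-2a},\qquad|E_3|\le g\varrho^{1-2a},\qquad\|g\|_{L^\infty_tL^\ell_x}\lesssim1.\tag{5.3}$$
Differences obey the same bounds, with $\|g\|_{L^\infty_tL^\ell_x}$ controlled by the distance between the two pairs.

Put $\epsilon=1-3/\ell-\delta>0$. The standard Gaussian bounds give
$$|\mathsf G|+|\nabla_x\mathsf G|+|\nabla_y\mathsf G|\lesssim\min\big(\mathsf d^{-4},\,T^{\epsilon/2}\mathsf d^{-4-\epsilon}\big).$$
For $Q$ and $\hat p$, use the first bound and (5.1) with Lebesgue measure. For the terms in (5.3), use the second bound and the measure $g\,dx\,dt$. By Hölder's inequality it has $\theta=5-3/\ell$, so (5.1) gains exactly the factor $\varrho^\delta$. We obtain
$$\|(\hat p,\hat q)\|\lesssim\eta^2+T^{\epsilon/2},$$
with Lipschitz constant $O(\eta+T^{\epsilon/2})$. Choosing first $\eta$ and then $T$ small gives a fixed point, continuous in $\bar n$.

**The data.** We have $n_0=\bar n+\chi W(-T)$ and $c_0=\chi Z(-T)$. They are smooth by interior regularity for (5.2), because $F=0$ before time $-T$. They are constant near $\partial\Omega$.

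Since $0<\int\chi W(-T)<3M/4$, the intermediate value theorem gives $\bar n>0$ with $\int n_0=M$. Then $n_0>0$. Adding a multiple of $e^{-t}$ to $c$ preserves (1.1), so we can also arrange $c_0>0$.

On each $[-T,t']$ with $t'<0$, we have a mild solution with $n,c,\nabla c$ bounded and $u\in L^\infty_tL^\ell_x$, $\ell>3$. Standard parabolic and Stokes regularity make it the classical solution. Finally, $|n-N|\lesssim\varrho^{-\beta}$ by construction. This proves Theorem 1(b). ∎

## 6. Proof of Theorem 2

Put $w=G'(n)-c$ and $g=\Delta c-c+n$, and define
$$E=\|c\|_{H^1}^2,\qquad K=E+\int G(n),\qquad\mathcal D=\int n(1+n)^{-\alpha}|\nabla w|^2+\int g^2.$$
Along the solution, $\|n\|_1,\|c\|_1\le L$. Integration by parts gives
$$\mathcal F'=-\mathcal D-\int\nabla c\cdot(\nabla u)\nabla c,\qquad\mathcal F=\int G(n)-\frac E2-\int gc.\tag{6.1}$$
Nash's inequality gives $\|c\|_2\lesssim K^{3/10}$.

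**Lemma 6.1.** *If $\mathcal F\le0$, then $K\le C(1+\mathcal D^{5/6})$, where $C=C(\Omega,\alpha,L)$.*

*Proof.* Otherwise there is a sequence of states with $\mathcal F\le0$, $K\to\infty$ and $\mathcal D\le K^{6/5}$. Then $\int gc=o(K)$, so
$$\int G(n)\le E/2+o(K).\tag{6.2}$$

*The concentration set.* Let $c_1=(1-\Delta)^{-1}n$, with Neumann conditions, and $c_2=c-c_1$. The Green function is $O(|x-y|^{-1})$, so $\|c_1\|_2\lesssim1$. Thus $\|c_2\|_{H^1}^2=-\int gc_2=o(K)$.

Let $\Sigma=\{c_1>K^{1/2}\}$. Testing the equation for $c_1$ with $\min(c_1,K^{1/2})$ gives $\int_{\Omega\setminus\Sigma}|\nabla c_1|^2\le LK^{1/2}$. Therefore
$$\int_{\Omega\setminus\Sigma}|\nabla c|^2=o(K).\tag{6.3}$$

*Its projections are small.* Fix a finite partition of unity $\chi_j\ge0$ on $\overline\Omega$, subordinate to charts that flatten the boundary to $\{y_3=0\}$. By interpolation between $L^1$ and $L^{1+\alpha}$, choose $k\in(1,2)$ with $\|n\|_k\lesssim K^{1/8}$.

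On the plane with $y_i'$ fixed, the $L^{k'}$ norm of $|y-y'|^{-1}$ is $C|y_i-y_i'|^{2/k'-1}$, which is locally integrable in $y_i$. Hölder's inequality on planes therefore gives, on the support of $\chi_j$,
$$\int\Big(\sup_{y_i\text{ fixed}}c_1\Big)dy_i\lesssim1+\|n\|_k.$$
So the projection $I_{ij}$ of $\Sigma\cap\{\chi_j>0\}$ onto the $i$-th coordinate axis has measure $O(K^{-3/8})$.

*A vector field.* Let $X_j$ have components $\int_0^{y_i}\mathbf 1_{I_{ij}}$ in the $j$-th chart, and put $X=\sum\chi_jX_j$. This field is uniformly Lipschitz and tangent to $\partial\Omega$. It satisfies
$$\|X\|_\infty\lesssim K^{-3/8},\qquad\nabla\cdot X\le3+o(1),\qquad\nabla X=I+o(1)\ \text{ on }\Sigma.$$

*The Pohozaev identity.* Let $\pi(n)=\int_0^n(1+\xi)^\alpha d\xi$ and
$$\mathbb T=\nabla c\otimes\nabla c-\tfrac12(|\nabla c|^2+c^2)I+\pi(n)I.$$
Then $\nabla\cdot\mathbb T=g\nabla c+n\nabla w$, and $\mathbb T\nu\cdot X=0$ on the boundary. Consequently
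$$\Big|\int\mathbb T:\nabla X\Big|\lesssim\|X\|_\infty\mathcal D^{1/2}K^{1/2}=o(K).$$
With (6.3), this gives $E/2\le3\int\pi(n)+o(K)$.

Since $\pi(n)/G(n)\to\alpha$ as $n\to\infty$, (6.2) now yields $(1-3\alpha)E\le o(K)$. Using (6.2) again gives $K=o(K)$, a contradiction. ∎

While $\mathcal F\le0$, Lemma 6.1 and (6.1) imply
$$-\mathcal F\lesssim K+\mathcal D^{1/2}K^{3/10}\lesssim1+\mathcal D^{5/6}.$$
It follows that
$$(-\mathcal F)'\ge\mathcal D-CK\ge\tfrac12\mathcal D-C\ge C^{-1}(-\mathcal F)^{6/5}-C.$$
If $-\mathcal F(n_0,c_0)$ is large enough, the classical solution therefore ceases to exist before time $1$. By the standard continuation criterion, $\|n\|_\infty$ becomes unbounded. This proves Theorem 2. ∎

To obtain such data, take smooth positive $\bar n,\bar c$ with $\int\bar n=M$, and a bump function $\zeta\ge0$ of integral one. Fix $0<\eta<1$ and $3\alpha<b<1$, and put
$$n_0=(1-\eta)\bar n+\eta M\varepsilon^{-3}\zeta\Big(\frac{x-x_0}\varepsilon\Big),\qquad c_0=\bar c+\varepsilon^{-b}\zeta\Big(\frac{x-x_0}\varepsilon\Big).$$
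Their $L^1$ norms stay bounded as $\varepsilon\downarrow0$, while
$$\mathcal F(n_0,c_0)\le C(1+\varepsilon^{-3\alpha}+\varepsilon^{1-2b})-C^{-1}\varepsilon^{-b}\to-\infty.$$
Since $\eta$ is arbitrary, blow-up data are $L^1\times L^1$-dense among positive data of each mass.

## References

1. M. Brenner, P. Constantin, L. Kadanoff, A. Schenkel, S. Venkataramani, *Diffusion, attraction and collapse*, Nonlinearity 12 (1999).
2. X. Cao, M. Fuest, *Finite-time blow-up in fully parabolic quasilinear Keller–Segel systems with supercritical exponents*, arXiv:2409.19388.
3. T. Cieślak, C. Stinner, *New critical exponents in a fully parabolic quasilinear Keller–Segel system and applications to volume filling models*, J. Differential Equations 258 (2015).
4. C. Collot, P. Raphaël, J. Szeftel, *On the stability of type I blow up for the energy super critical heat equation*, Mem. Amer. Math. Soc. 260 (2019).
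5. J. Dávila, M. del Pino, J. Wei, *Singularity formation for the two-dimensional harmonic map flow into $S^2$*, Invent. Math. 219 (2020).
6. Y. Giga, *Solutions for semilinear parabolic equations in $L^p$ and regularity of weak solutions of the Navier–Stokes system*, J. Differential Equations 62 (1986).
7. M. Herrero, E. Medina, J. Velázquez, *Self-similar blow-up for a reaction-diffusion system*, J. Comput. Appl. Math. 97 (1998).
8. M. Herrero, J. Velázquez, *A blow-up mechanism for a chemotaxis model*, Ann. Scuola Norm. Sup. Pisa 24 (1997).
9. D. Horstmann, G. Wang, *Blow-up in a chemotaxis model without symmetry assumptions*, European J. Appl. Math. 12 (2001).
10. Z. Hu, A. Kiselev, Y. Yao, *Suppression of chemotactic singularity by buoyancy*, Geom. Funct. Anal. (2025).
11. D. Joseph, T. Lundgren, *Quasilinear Dirichlet problems driven by positive sources*, Arch. Ration. Mech. Anal. 49 (1973).
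12. A. Kiselev, X. Xu, *Suppression of chemotactic explosion by mixing*, Arch. Ration. Mech. Anal. 222 (2016).
13. Z. Li, T. Zhou, *Finite-time blowup for Keller–Segel–Navier–Stokes system in three dimensions*, arXiv:2404.17228.
14. K. Lin, W. Zhang, *Finite-time blow-up criterion for the fully parabolic Keller–Segel system in higher dimension*, arXiv:2612.01090.
15. V. T. Nguyen, Z.-A. Wang, K. Zhang, *Infinitely many self-similar blow-up profiles for the Keller–Segel system in dimensions 3 to 9*, arXiv:2503.02263.
16. M. Winkler, *Finite-time blow-up in the higher-dimensional parabolic-parabolic Keller–Segel system*, J. Math. Pures Appl. 100 (2013).
17. M. Winkler, *Does fluid interaction affect regularity in the three-dimensional Keller–Segel system with saturated sensitivity?*, arXiv:1806.09177.
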